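\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ve}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}

\title{Global in Time Vortex Configurations with Arbitrary Initial Positions for the $2$D Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $N$ positive circulations and any $N$ distinct points of the plane, we construct for every small $\ve$ a solution of the $2$D Euler equations, defined for all $t\in\R$, whose vorticity is supported in $N$ cores of diameter at most $3\ve$. The cores start at the given points and stay uniformly separated, and their centres solve the Kirchhoff--Routh system up to an error $O(\ve^2)$, uniformly in time. Each core is a vortex patch bounded by an analytic vortex sheet. The solutions lie on an exact $4N$-dimensional invariant manifold of the Euler equations, which owes its existence to the Kelvin--Helmholtz instability. The same construction gives a compact invariant set of five-vortex solutions with positive topological entropy.
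\end{abstract}

\section{Introduction}

We study the incompressible Euler equations in the plane, which we identify with $\C$:
\begin{equation}\label{euler}
\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0 .
\end{equation}
The vorticity $\omega=\operatorname{curl}u$ will be a compactly supported measure, and it determines $u$ through
\begin{equation}\label{BS}
\overline{u(z,t)}=\frac1{2\pi i}\int\frac{d\omega(y,t)}{z-y}.
\end{equation}
If $\omega$ is close to $\sum_{j=1}^Nm_j\delta_{\xi_j(t)}$, one expects the points $\xi_j$ to obey the Kirchhoff--Routh system
\begin{equation}\label{KR}
\overline{\dot\xi_j}=\sum_{l\ne j}\frac{m_l}{2\pi i\,(\xi_j-\xi_l)},\qquad\text{with Hamiltonian}\qquad H(\xi)=-\frac1{2\pi}\sum_{l<j}m_lm_j\log|\xi_j-\xi_l| .
\end{equation}
On bounded time intervals without collisions this was justified by Marchioro and Pulvirenti \cite{MP}, and with a precise description of the cores by D\'avila, del Pino, Musso and Wei \cite{DDMW}. Longer intervals, which are finite for each core size $\ve$, are reached in \cite{BM,Meyer}.

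\medskip
D\'avila, del Pino, Musso and Parmeshwar \cite{DDMP2} point out that a general long-time counterpart of these results is missing, although point vortices typically never collide. The results valid for infinite time concern special motions. Besides relative equilibria, they cover configurations that disperse \cite{Zbarsky,DDMP1,DDMP2,CJY}, certain periodic orbits \cite{HHM,HHR}, and one vortex or one pair of opposite signs trapped near an energy extremum in a bounded domain \cite{CW}.

\medskip
The basic general case is that of circulations of one sign. Conservation of $H$ and of $\sum m_j|\xi_j|^2$ then keeps every solution of \eqref{KR} bounded and away from collisions. The vortices strain one another for ever, and for $N\ge4$ their motion is in general not integrable, so neither decay nor periodicity is available. In this paper we treat this case, for all $N$ and all initial positions, in the following class of solutions.

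\begin{definition}\label{def}
An \emph{$N$-core solution} of \eqref{euler} is a field \eqref{BS} with $\omega=\sum_{j=1}^N\omega_j$,
\begin{equation}\label{core}
\omega_j(t)=2\lambda\,\mathbf 1_{D_j(t)}\,dA+\gamma_j\,z_j(\cdot,t)_{\#}d\alpha .
\end{equation}
Here $\lambda,\gamma_j$ are constants, the $D_j(t)$ are bounded domains with disjoint closures, and $z_j(\cdot,t)$ is a real analytic embedding of $\R/2\pi\mathbb Z$ onto $\partial D_j(t)$, of class $C^1$ in $t$. We require that, on each side of the curves, $u$ is $C^1$ up to the boundary and solves \eqref{euler} classically, that the curves move with the normal velocity of the fluid, and that the pressure is continuous.
\end{definition}

Each core is thus a patch bounded by a vortex sheet. Unlike point vortices, these are genuine distributional solutions of \eqref{euler}. Their velocity is bounded at each time, and they satisfy the local energy equality. Our main result is the following.

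\begin{theorem}\label{teo1}
Let $N\ge2$, let $m_1,\dots,m_N>0$, and let $\xi^0_1,\dots,\xi^0_N$ be any distinct points. There is $C>0$ such that for all small $\ve>0$ there exists an $N$-core solution $\omega_\ve=\sum_j\omega_{\ve,j}$, defined for all $t\in\R$, with the following properties. The core $\omega_{\ve,j}$ has circulation $m_j$, area $\pi\ve^2$, diameter at most $3\ve$ and total variation at most $C$. The centres $\xi_j(t)=m_j^{-1}\int z\,d\omega_{\ve,j}$ satisfy $\xi_j(0)=\xi_j^0$ and, for all $t\in\R$,
\[
\supp\omega_{\ve,j}(t)\subset B_{C\ve}(\xi_j(t)),\qquad C^{-1}\le|\xi_j(t)-\xi_l(t)|\le C\quad(l\neq j),
\]
\begin{equation}\label{KRerr}
\Big|\,\overline{\dot\xi_j}-\sum_{l\ne j}\frac{m_l}{2\pi i\,(\xi_j-\xi_l)}\Big|\le C\ve^2 .
\end{equation}
\end{theorem}

In particular $\omega_\ve(t)-\sum_jm_j\delta_{\xi_j(t)}\rightharpoonup0$ as $\ve\to0$, uniformly in $t\in\R$. By Gronwall's inequality, $\xi$ stays within $\ve$ of an exact solution of \eqref{KR} on \emph{every} time interval of length $C^{-1}|\log\ve|$. No symmetry, stability or non-resonance condition is assumed.

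\medskip
Theorem \ref{teo1} comes from an exact reduction of the Euler equations to an ODE in $\R^{4N}$, valid for circulations of any sign. This is Theorem \ref{manifold} below. The reduced dynamics can be chaotic.

\begin{theorem}\label{teo2}
There are a compact set $\mathcal K\subset L^2_{\rm loc}(\R^2)$ of velocity fields and a continuous flow on $\mathcal K$ with positive topological entropy, whose orbits are $5$-core solutions with fixed positive circulations, supported in a fixed disc. More precisely, an iterate of a Poincar\'e map of this flow has a compact invariant subset that factors onto the full shift on two symbols.
\end{theorem}

Chaotic invariant sets of the Euler equations were obtained by Torres de Lizaur \cite{TdL} on Riemannian manifolds of high dimension. In Theorem \ref{teo2} the chaos lies in the motion of finitely many planar vortices. It does not come from non-uniqueness of weak solutions, since the flow on $\mathcal K$ is that of a Lipschitz vector field.

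\medskip
Let us state what is not claimed. Our solutions are less regular than those of \cite{DDMW,DDMP2}: the tangential velocity jumps across the boundary of each core, and each core contains vorticity of both signs. We do not prove Theorem \ref{teo1} for bounded vorticity. Nor do we claim that $\xi$ stays close to one fixed solution of \eqref{KR} for all time, or that the solutions are stable under general perturbations of the data.

\medskip
Instability is in fact our main tool. Duchon and Robert \cite{DR} used the ellipticity of the vortex sheet equation, in Wiener algebras, to construct global solutions that decay to a flat sheet, and our function spaces are modelled on theirs. Centre manifolds for ill-posed elliptic equations go back to Kirchg\"assner \cite{Kirch} and Mielke \cite{Mielke}. Small closed sheets near steadily rotating or translating point vortices were constructed in \cite{CQZ,Cuba}. For the local theory of analytic sheets and their approximation by smooth flows see \cite{SSBF,EFM}, and for the point vortex limit of a small rigid body see \cite{GLS}. The new ingredient here is a core that is unstable in \emph{every} mode of deformation and so stiff that it moves like a rigid disc. The next section explains how these two properties are used.

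\section{Scheme of the proof}\label{scheme}

A core with bounded vorticity has infinitely many neutral modes, which the other vortices may excite over an infinite time. We choose a core for which all but finitely many modes are hyperbolic. Those modes are then determined by the requirement that they stay bounded for $t\in\R$. The internal modes that remain have positive energy and are controlled by the conservation laws.

\subsection{The shielded vortex}

The field $u=i(z-c)\mathbf 1_{B_r(c)}$, with pressure $\frac12(|z-c|^2-r^2)\mathbf 1_{B_r(c)}$, is a steady solution: a disc in rigid rotation inside fluid at rest. Its boundary sheet cancels the circulation of the patch. In Appendix \ref{app} we show that its perturbations of angular frequency $k\ge2$ grow or decay at the rate $\frac12\sqrt{k^2-1}$. The frequency $k=1$ carries the position and the velocity of the disc.

We multiply $N$ such vortices by a large constant $\lambda$ and add the circulations $m_j$ to their sheets. Velocities of order one then deform the discs only by $O(\lambda^{-2})$. This is why the reduction will be valid on the whole region that the conservation laws allow.

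\subsection{Vortex trajectories}

We now describe the dynamics in the limit $\lambda\to\infty$. Fix $m_j\in\R$ and $r_j>0$, and put $r_*=\max r_j$. For a measure $\mu$ set
\[
E[\mu]=-\frac1{4\pi}\iint\log|z-y|\,d\mu(z)\,d\mu(y),\qquad I[\mu]=\int|z|^2d\mu .
\]
Let $\mu=\sum\mu_j$, where $\mu_j$ is a real density of finite energy on the circle $|z-c_j|=r_j$. It is determined by its moments $M_{j,n}=\int(z-c_j)^nd\mu_j$, $n\ge0$. Given $w\in\C^N$, we prescribe
\begin{equation}\label{M01}
M_{j,0}=m_j,\qquad M_{j,1}=2\pi i\,r_j^2w_j .
\end{equation}
Let $d=\min_{l\ne j}|c_j-c_l|>2r_*$. Expanding the logarithm gives
\begin{equation}\label{Emu}
\begin{aligned}
E[\mu]={}&H(c)-\sum_j\frac{m_j^2}{4\pi}\log r_j+\sum_j\sum_{n\ge1}\frac{|M_{j,n}|^2}{4\pi n\,r_j^{2n}}\\
&+\Re\sum_{l<j}\ \sum_{n+k\ge1}\frac{(-1)^n(n+k-1)!}{2\pi\,n!\,k!}\,\frac{M_{j,n}M_{l,k}}{(c_j-c_l)^{n+k}} .
\end{aligned}
\end{equation}
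Define $A_{j,n}$ by the Taylor expansion at $c_j$ of the field of the other circles:
\begin{equation}\label{A}
\sum_{l\ne j}\frac1{2\pi i}\int\frac{d\mu_l(y)}{z-y}=\sum_{n\ge0}A_{j,n}(z-c_j)^n .
\end{equation}
Gradients with respect to a complex variable are written as complex numbers, and $a\cdot b=\Re(\bar ab)$.

\begin{lemma}\label{discs}
There is $S_0=S_0(N)$ such that, for $d>S_0r_*$, the energy \eqref{Emu} has a unique minimiser subject to \eqref{M01}. It is characterised by
\begin{equation}\label{circle}
M_{j,n}=-2\pi i\,r_j^{2n}\,\overline{A_{j,n-1}},\qquad n\ge2 .
\end{equation}
The minimum $\cE(c,w)$ satisfies
\begin{equation}\label{grad}
\nabla_{w_j}\cE=2\pi r_j^2\big(w_j+\overline{A_{j,0}}\big),\qquad -i\nabla_{c_j}\cE=\overline{\textstyle\sum_{n\ge0}A_{j,n}M_{j,n}},
\end{equation}
and, for bounded $w$,
\begin{equation}\label{Efar}
\cE+\sum_j\frac{m_j^2}{4\pi}\log r_j=H(c)+\pi\sum_jr_j^2|w_j|^2+O(d^{-1}).
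\end{equation}
The left side of \eqref{Efar} and the moments of the minimiser are real analytic in $(c,w,m,r_1^2,\dots,r_N^2)$ up to $r_j=0$. Imposing $M_{j,n}=0$ for one $j$ and all $n\ge2$ changes the minimum by $O(r_j^4)$.
\end{lemma}

\begin{proof}
Use the variables $\mathsf x_{j,n}=M_{j,n}/(\sqrt n\,r_j^n)$, $n\ge2$, in $\ell^2$. The quadratic part of \eqref{Emu} is $|\mathsf x|^2/4\pi$ plus a form with entries at most $\sqrt{nk}\,(2r_*/d)^{n+k}$. It is therefore positive definite for large $S_0$. The linear part is $O(d^{-1})$, which gives \eqref{Efar}. Every interaction term containing $\mathsf x_{j,n}$ has a factor $r_j^n$, which gives the last assertion. The functional on the left of \eqref{Efar} is analytic in $\mathsf x$ and all the parameters, and it is invariant under $(r_j,\mathsf x_{j,n})\mapsto(-r_j,(-1)^n\mathsf x_{j,n})$. This gives analyticity in $r_j^2$.

The interaction of $\mu_j$ with the other circles is $-\int\Psi_j\,d\mu_j$, where
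\[
\Psi_j(z)=\frac1{2\pi}\sum_{l\ne j}\int\log|z-y|\,d\mu_l(y)=\Psi_j(c_j)+\Re\sum_{n\ge1}\frac{iA_{j,n-1}}n(z-c_j)^n .
\]
Varying $M_{j,n}$ gives \eqref{circle}. At the minimiser we may differentiate in $w_j$ and $c_j$ with the higher moments fixed, and this gives \eqref{grad}.
\end{proof}

We denote by $Z$ the vector field of the system
\begin{equation}\label{rigid}
2\pi r_j^2\,\dot c_j=\nabla_{w_j}\cE,\qquad \frac d{dt}\big(m_jc_j+2\pi i\,r_j^2w_j\big)=-i\nabla_{c_j}\cE ,
\end{equation}
and we set
\[
\cI(c,w)=\sum_j\big(m_j|c_j|^2-4\pi r_j^2\Im(\bar c_jw_j)\big).
\]
One may think of \eqref{rigid} as describing $N$ rigid discs with circulations $m_j$ and the density of the fluid. The variable $w_j$ is the velocity of the $j$-th disc relative to the flow induced by the others.

\subsection{Construction of a solution}

\begin{theorem}\label{manifold}
There is $S=S(N)\ge S_0$ with the following property. Let $m_j\in\R$, $r_j>0$ and $V>0$ be arbitrary, and let
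\[
\cU=\big\{(c,w)\in\C^{2N}:\ |c_j-c_l|>Sr_*\ \text{ for } l\ne j,\quad |w_j|<V\big\}.
\]
For all large $\lambda$ there are a bounded Lipschitz vector field $Z_\lambda$ and vorticities $\omega[c,w]=\sum\omega_j$ of the form \eqref{core}, for $(c,w)\in\cU$, such that:
\begin{enumerate}
\item[(i)] The core $\omega_j$ has circulation $m_j$ and area $\pi r_j^2$, and $|z_j-c_j|=r_j+O(\lambda^{-2})$. The curves $z_j\in C^1$ and the velocity $u\in L^2_{\rm loc}$ depend continuously on $(c,w)$.
\item[(ii)] For every integral curve of $Z_\lambda$ in $\cU$, the vorticity $\omega[c(t),w(t)]$ is an $N$-core solution, and it conserves $E$ and $I$.
\item[(iii)] $Z_\lambda=Z+O(\lambda^{-1})$, and $\int z\,d\omega_j=m_jc_j+2\pi i\,r_j^2w_j+O(\lambda^{-1})$.
\item[(iv)] With constants $E_\lambda,I_\lambda$ independent of $(c,w)$,
\[
E[\omega]=E_\lambda+\cE+o(1),\qquad I[\omega]=I_\lambda+\cI+O\big(\lambda^{-1}(1+|c|)\big).
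\]
\item[(v)] $Z_\lambda$ and $\omega[\cdot]$ are equivariant under rotations and under permutations of cores with equal $(m_j,r_j)$. Up to these permutations, $\omega[c,w]$ determines $(c,w)$.
\end{enumerate}
All error terms are uniform on $\cU$ as $\lambda\to\infty$.
\end{theorem}

Two features of this statement matter. The constant $V$ is arbitrary, and $\cU$ contains configurations with arbitrarily large separations. Together they let us fix $\lambda$ independently of $\ve$ in Theorem \ref{teo1}.

We derive the equation of the curves in Section \ref{contour} and prove Theorem \ref{manifold} in Section \ref{construct}. Theorems \ref{teo1} and \ref{teo2} are deduced in Sections \ref{proof1} and \ref{proof2}.

\section{The Contour Equation}\label{contour}

Put $\delta=1/\lambda$. In this section and the next we work with patches of vorticity $2$ and circulations $\delta m_j$. The symmetry $\omega(t)\mapsto\lambda\omega(\lambda t)$ restores the normalisation of Theorem \ref{manifold}. Constants $C$ may depend on $N,m,r,V$, but not on $\delta$ or $(c,w)$.

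\subsection{Parametrisation of the cores}

Write $\zeta=e^{i\alpha}$ and $\zeta'=e^{i\alpha'}$, and let $\phi_k$ denote the coefficient of $\zeta^k$ in a function $\phi$. We take
\begin{equation}\label{ansatz}
z_j=c_j+\hat z_j,\qquad \hat z_j=\zeta(r_j+h_j),\qquad \omega_j=2\,\mathbf 1_{D_j}dA+\Big(\frac{\delta m_j}{2\pi}-r_j^2\Big)(z_j)_\#d\alpha ,
\end{equation}
with $h_j$ small and complex valued. Then $\partial_\alpha z_j=i\zeta(r_j+g_j)$, where $g_j=h_j-i\partial_\alpha h_j$. We decompose
\begin{equation}\label{decomp}
h_j=h_{j,0}+\delta f_j,\qquad f_j=-i(\bar w_j\zeta+w_j\zeta^{-1})+y_j,
\end{equation}
where $y_j$ contains only frequencies $|k|\ge2$ and
\begin{equation}\label{h0}
h_{j,0}=\Big(r_j^2-\delta^2\sum_{k\ne0}(k+1)|f_{j,k}|^2\Big)^{1/2}-r_j .
\end{equation}
The area of $D_j$ is $\frac12\int(r_j+\bar h_j)(r_j+g_j)\,d\alpha$, which equals $\pi r_j^2$ by \eqref{h0}. Hence $\omega_j$ has circulation $\delta m_j$. The unknowns are $x=(c,w)$ and $y=(y_1,\dots,y_N)$.

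The Cauchy--Pompeiu formula, applied to $\overline{z-c_j}$, gives
\begin{equation}\label{cauchy}
\frac1{2\pi i}\int\frac{d\omega_j(z')}{z-z'}=-i\,\overline{(z-c_j)}\,\mathbf 1_{D_j}(z)+\frac1{2\pi i}\int_0^{2\pi}\frac{q_j(\alpha')\,d\alpha'}{z-z_j(\alpha')},
\end{equation}
with the small density
\[
q_j=\frac{\delta m_j}{2\pi}+r_j(\bar h_j+g_j)+\bar h_jg_j .
\]
Likewise, Green's formula gives $\int\varphi\,d\omega_j=\int\varphi(z_j)q_j\,d\alpha$ for $\varphi$ holomorphic near $\overline{D_j}$.

Define $Q_j$ by $z_j(\alpha)-z_j(\alpha')=(\zeta-\zeta')(r_j+Q_j)$, so that
\begin{equation}\label{Q}
Q_j=\sum_kh_{j,k}\frac{\zeta^{k+1}-\zeta'^{\,k+1}}{\zeta-\zeta'} .
\end{equation}
The curve $z_j$ is embedded when $|Q_j|<r_j$. Set
\begin{equation}\label{P}
\cP\phi=\frac\zeta\pi\,{\rm p.v.}\!\int_0^{2\pi}\frac{\phi(\zeta,\zeta')}{\zeta-\zeta'}\,d\alpha',\qquad\text{so that}\qquad \cP(\zeta^k\zeta'^{\,n})=\begin{cases}\zeta^{k+n},&n\le0,\\-\zeta^{k+n},&n\ge1.\end{cases}
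\end{equation}
By \eqref{cauchy} and Plemelj's formula, the mean of the two traces of $u$ on the $j$-th curve is
\[
u_{\rm av}=\frac{i\zeta}2\Big(r_j+h_j+\overline{\cP\Big[\frac{q_j(\alpha')}{r_j+Q_j}\Big]}\Big)+\overline{W_j(z_j)},\qquad W_j(z)=\sum_{l\ne j}\frac1{2\pi i}\int\frac{q_l(\alpha')\,d\alpha'}{z-z_l(\alpha')} .
\]

\begin{lemma}\label{BR}
Suppose that the curves \eqref{ansatz}--\eqref{h0} are analytic and embedded, bound domains with disjoint closures, and are $C^1$ in $t$ with values in $C^3$. Suppose also that
\begin{equation}\label{BReq}
\partial_tz_j=u_{\rm av}-\big(\tfrac12+\tau_j(t)\big)\partial_\alpha z_j+\nu_j(t)\zeta
\end{equation}
for some real $\tau_j,\nu_j$. Then $\nu_j=0$ and $\omega$ is an $N$-core solution. It conserves $E$ and $I$, and
\begin{equation}\label{impulse}
\frac d{dt}\int z\,d\omega_j=\overline{\int W_j\,d\omega_j}.
\end{equation}
\end{lemma}

\begin{proof}
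The area of $D_j$ is constant and $u$ has no flux through $\partial D_j$. The flux of $\zeta$ is $2\pi(r_j+h_{j,0})\ne0$. Hence $\nu_j=0$, and the curves move with the normal velocity of the fluid.

We drop the index $j$. By \eqref{cauchy}, $u$ is $C^1$ up to the boundary on each side. There its vorticity is constant, so $a=\partial_tu+u\cdot\nabla u$ is curl free. Let $u^\pm(\alpha,t)$ be the outer and inner traces. Since $z_t-u^\pm$ is tangent to the curve, the chain rule gives
\[
a^\pm\cdot z_\alpha=\partial_t(u^\pm\cdot z_\alpha)-\partial_\alpha\big(u^\pm\cdot z_t-\tfrac12|u^\pm|^2\big).
\]
The jump $(u^+-u^-)\cdot z_\alpha$ is the constant $\gamma=\delta m/2\pi-r^2$. The jump of the last bracket is $(u^+-u^-)\cdot(z_t-u_{\rm av})=-(\frac12+\tau)\gamma$, which does not depend on $\alpha$. Hence $a^+\cdot z_\alpha=a^-\cdot z_\alpha$.

Inside each core $a$ is a gradient. So $a^+$ has no circulation around any core, and $a$ is a gradient outside as well. The jump of the pressure is constant along each curve, and we remove it by adding a constant inside.

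Next, with $\Gamma=\delta\sum m_j$, we have $E=\lim_{R\to\infty}\big(\frac12\int_{B_R}|u|^2-\frac{\Gamma^2}{4\pi}\log R\big)$. On $\partial B_R$ the pressure is bounded and the normal velocity is $O(R^{-2})$. The local energy equality therefore shows that $E$ is constant.

Finally, $\frac d{dt}\int\varphi\,d\omega_j=\int\nabla\varphi\cdot u_{\rm av}\,d\omega_j$ for smooth $\varphi$, where $u_{\rm av}=u$ off the curves. The tangential term of \eqref{BReq} contributes an exact derivative in $\alpha$ and drops out. Take $\varphi=z$ and $\varphi=|z|^2$ and symmetrise the double integrals. As the Biot--Savart kernel is odd and orthogonal to its argument, we obtain \eqref{impulse} and $\dot I=0$.
\end{proof}

After division by $\zeta$, equation \eqref{BReq} reads
\begin{equation}\label{heq}
\zeta^{-1}\dot c_j+\dot h_j=F_j-i\tau_j(r_j+g_j)+\nu_j,
\end{equation}
where
\[
F_j=\frac i2\Big(h_j-g_j+\overline{\cP\Big[\frac{q_j(\alpha')}{r_j+Q_j}\Big]}\Big)+\zeta^{-1}\overline{W_j(z_j)} .
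\]
We choose $\tau_j=\Im F_{j,0}/(r_j+h_{j,0})$. The zero frequency of \eqref{heq} then holds for some real $\nu_j$, so only the frequencies $k\neq0$ remain to be solved.

\subsection{Function spaces}

For $\phi=\sum\phi_k(t)\zeta^k$ with continuous coefficients, $s\in\{0,1\}$ and $\eta\in\{0,\frac14\}$, let
\[
\|\phi\|_{s,\eta}=\sum_k(1+|k|)^s\,2^{|k|}\,|\phi_k|_\eta,\qquad |\phi_k|_\eta=\sup_{t\in\R}e^{-\eta|t|}|\phi_k(t)| .
\]
Norms of $N$-tuples are summed over $j$, and we omit $\eta$ for functions independent of $t$. For functions of $(\zeta,\zeta')$ we define $\|\cdot\|_{0,\eta}$ by giving $\zeta^k\zeta'^{\,n}$ the weight $2^{|k+n|}$. The $k$-th quotient in \eqref{Q} is, up to sign, a sum of $|k+1|$ monomials of total degree $k$. Thus
\begin{equation}\label{algebra}
\|\phi\psi\|_{0,\eta}\le\|\phi\|_{0,0}\|\psi\|_{0,\eta},\qquad \|\cP\phi\|_{0,\eta}\le\|\phi\|_{0,\eta},\qquad \|Q_j\|_{0,\eta}\le\|h_j\|_{1,\eta}.
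\end{equation}

We now modify the right side of \eqref{heq} for $x\notin\cU$. We replace $w_j$ by its radial retraction onto the disc $|w_j|\le V$. In $W_j(z_j)$ we replace $1/(z_j(\alpha)-z_l(\alpha'))$ by
\[
\frac{\kappa_{jl}}{1+\kappa_{jl}\big(\hat z_j(\alpha)-\hat z_l(\alpha')\big)},\qquad \kappa_{jl}=\frac{\overline{c_j-c_l}}{\max(|c_j-c_l|,Sr_*)^2}.
\]
Nothing changes on $\cU$, and the right side now depends on $x$ only through bounded Lipschitz functions. Its leading terms involve
\begin{equation}\label{K}
q_j^0=\frac{m_j}{2\pi}+r_j(\bar f_j+f_j-i\partial_\alpha f_j),\qquad K_j=\sum_{l\ne j}\frac1{2\pi i}\int\frac{\kappa_{jl}\,q_l^0(\alpha')\,d\alpha'}{1+\kappa_{jl}(r_j\zeta-r_l\zeta')},
\end{equation}
and the operator
\begin{equation}\label{L}
Lf=\frac i2\Big(i\partial_\alpha f+\overline{\cP\big[(\bar f+f-i\partial_\alpha f)(\alpha')\big]}\Big).
\end{equation}
Note that $\zeta^{-1}\overline{K_j}$ contains only negative frequencies.

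\begin{lemma}\label{structure}
Let $S\ge10$ and $\varrho>0$, and let $\delta$ be small. For continuous paths $x:\R\to\C^{2N}$ and $\|y\|_{1,0}\le\varrho$, the non-zero frequencies of the modified equation \eqref{heq} are those of
\begin{equation}\label{feq}
\delta^{-1}\zeta^{-1}\dot c_j+\dot f_j=Lf_j+\zeta^{-1}\overline{K_j(x,y)}+\delta R_j(x,y).
\end{equation}
The maps $K$ and $R$ act pointwise in time. With $C$ depending also on $\varrho$, both $T=K$ and $T=R$ satisfy
\begin{equation}\label{regular}
\|T(x,y)\|_{0,0}\le C,\qquad \|T(x,y)-T(\tilde x,\tilde y)\|_{0,\eta}\le C\big(|x-\tilde x|_\eta+\|y-\tilde y\|_{1,\eta}\big).
\end{equation}
Moreover $K$ is affine in $y$ and, with $C_1$ independent of $\varrho$,
\begin{equation}\label{Ksmall}
\|\zeta^{-1}\overline{K(x,0)}\|_{0,0}\le C_1,\qquad \big\|\zeta^{-1}\overline{\big(K(x,y)-K(x,\tilde y)\big)}\big\|_{0,\eta}\le\frac{8N}S\|y-\tilde y\|_{1,\eta}.
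\end{equation}
\end{lemma}

\begin{proof}
Call an expression \emph{regular} if it satisfies \eqref{regular} uniformly in $\delta$. By \eqref{algebra}, regularity is preserved by sums, products, conjugation, $\cP$, Fourier projections and integration in $\alpha'$. It is also preserved by substitution into a power series whose radius of convergence exceeds the bound in $\|\cdot\|_{0,0}$.

The expressions $\kappa_{jl}$, $f_j$, $\partial_\alpha f_j$, $\delta^{-2}h_{j,0}$ and $\delta^{-1}Q_j$ are regular. Hence so are $\delta^{-2}(q_j-\delta q_j^0)$ and $\delta^{-1}\big((r_j+Q_j)^{-1}-r_j^{-1}\big)$. For each fixed $\alpha'$,
\[
\big\|\kappa_{jl}\big(\hat z_j-\hat z_l(\alpha')\big)\big\|_{0,0}\le\frac{3r_*+C\delta}{Sr_*}\le\frac12 .
\]
It follows that $K_j$ and $\delta^{-2}(W_j(z_j)-\delta K_j)$ are regular. Therefore
\[
F_j=\delta\Big(\frac{im_j}{4\pi r_j}+Lf_j+\zeta^{-1}\overline{K_j}\Big)+\delta^2\cdot(\text{regular}),
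\]
and $\delta^{-2}\tau_jg_j$ is regular. This gives \eqref{feq} and \eqref{regular}.

The kernel in \eqref{K} has norm at most $2/(Sr_*)$. The part of $q_l^0$ that depends on $y_l$ has norm at most $2r_*\|y_l\|_{1,\eta}$, and $\|\zeta^{-1}\|_0=2$. This gives \eqref{Ksmall}.
\end{proof}

\section{Constructing the Invariant Manifold}\label{construct}

\subsection{Fixed point formulation}

Let $\Pi$ be the projection onto the frequencies $|k|\ge2$. By Lemma \ref{green}, the equation $\dot y=Ly+\phi$ with $\phi=\Pi\phi$ has a unique bounded solution $y=\mathcal G\phi$, and $\|\mathcal G\phi\|_{1,\eta}\le C_0\|\phi\|_{0,\eta}$ with $C_0$ absolute. Thus $\mathcal G$ recovers the derivative lost by the nonlinearity. We fix
\[
S=\max(10,\,S_0,\,16NC_0),\qquad \varrho=4C_0C_1+1 .
\]
The frequencies $|k|\ge2$ of \eqref{feq} become
\begin{equation}\label{yeq}
y=\mathcal G\,\Pi\big(\zeta^{-1}\overline{K(x,y)}+\delta R(x,y)\big).
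\end{equation}
By \eqref{Lk}, $(Lf_j)_1=0$ and $(Lf_j)_{-1}=w_j$. So the frequencies $\pm1$ are
\begin{equation}\label{xeq}
\dot w_j=-i\delta\,\overline{R_{j,1}},\qquad \dot c_j=\delta\big(w_j+\overline{K_{j,0}}+\delta R_{j,-1}+\delta\,\overline{R_{j,1}}\big),
\end{equation}
with $w_j$ retracted on the right. We write \eqref{xeq} as $\dot x=\delta G(x,y)$. The function $G$ is bounded and Lipschitz, uniformly in $\delta$.

\begin{lemma}\label{fixed}
For small $\delta$ there is a map $y_\delta$ from $\C^{2N}$ into the ball $\|y\|_1\le\varrho$, Lipschitz uniformly in $\delta$, with the following property. If $\dot x=\delta G(x,y_\delta(x))$, then $(x,y_\delta(x))$ solves the non-zero frequencies of \eqref{feq}, and $y_\delta(x(t))$ is $C^1$ in $t$ for the norm $\|\cdot\|_0$. Moreover
\begin{equation}\label{frozen}
\|y_\delta(x)-y^0(x)\|_1\le C\delta,
\end{equation}
where $y^0(x)$ is the time-independent solution of $Ly+\Pi\big(\zeta^{-1}\overline{K(x,y)}\big)=0$.
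\end{lemma}

\begin{proof}
\textbf{Step I: The hyperbolic modes.} Fix a continuous path $x$. By Lemma \ref{structure}, the right side of \eqref{yeq} maps the ball $\|y\|_{1,0}\le\varrho$ into itself, because $C_0C_1+\varrho/2+C\delta\le\varrho$. Its Lipschitz constant in $y$ is at most $\frac12+C\delta\le\frac34$ for both values of $\eta$. Taking $\eta=0$, we get a unique fixed point $Y[x]$. Taking $\eta=\frac14$, we get
\begin{equation}\label{Ylip}
\|Y[x]-Y[\tilde x]\|_{1,1/4}\le C|x-\tilde x|_{1/4}.
\end{equation}
By uniqueness, $Y$ commutes with time translations. Since $\dot Y=LY+\Pi(\zeta^{-1}\overline K+\delta R)$ has finite $\|\cdot\|_{0,0}$ norm, dominated convergence shows that $Y[x]$ is $C^1$ in $t$ for the norm $\|\cdot\|_0$.

\medskip
\textbf{Step II: The central modes.} Given $x_0$, consider the map
\[
x\mapsto x_0+\delta\int_0^tG(x,Y[x])\,dt'
\]
on paths with $|x|_{1/4}<\infty$. By \eqref{Ylip} its Lipschitz constant is $O(\delta)$. It therefore has a unique fixed point $x(\cdot\,;x_0)$, which is Lipschitz in $x_0$. Put $y_\delta(x_0)=Y[x(\cdot\,;x_0)](0)$.

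A time translate of a fixed point is again a fixed point, with a new initial value. Hence $Y[x](t)=y_\delta(x(t))$ for all $t$, and $x(\cdot\,;x_0)$ is the unique solution of the Lipschitz equation $\dot x=\delta G(x,y_\delta(x))$ through $x_0$.

\medskip
\textbf{Step III: Freezing the path.} Since $G$ is bounded, $|x(\cdot\,;x_0)-x_0|_{1/4}\le C\delta$. By \eqref{Ylip}, $y_\delta(x_0)$ is within $C\delta$ of the time-independent solution $Y[x_0]$ associated with the constant path. The contraction estimate shows that $Y[x_0]$ is within $C\delta$ of the solution of \eqref{yeq} with $\delta=0$, which is $y^0(x_0)$.
\end{proof}

\subsection{First approximation}

\begin{lemma}\label{first}
Let $x\in\cU$ and $y=y^0(x)$. Then $f_j$ is purely imaginary and $q_j^0$ is real. The measures $\mu_j=(c_j+r_j\zeta)_\#(q_j^0\,d\alpha)$ form the minimiser of Lemma \ref{discs}, and $K_j=\sum_nA_{j,n}r_j^n\zeta^n$.
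\end{lemma}

\begin{proof}
Let $k\ge2$. Since $\zeta^{-1}\overline{K_j}$ has no positive frequencies, \eqref{Lk} gives $f_{j,-k}=-\overline{f_{j,k}}$. By \eqref{decomp} this also holds for $k=1$. So $f_j$ is imaginary and $q_j^0=m_j/2\pi-ir_j\partial_\alpha f_j$ is real. Comparing \eqref{K} with \eqref{A} gives the formula for $K_j$.

The moments of $\mu_j$ are $M_{j,0}=m_j$ and $M_{j,k}=2\pi k\,r_j^{k+1}\overline{f_{j,k}}$ for $k\ge1$. In particular \eqref{M01} holds. For $k\ge2$, the equation at the frequency $-k$ is
\[
-ik\,\overline{f_{j,k}}+r_j^{k-1}\overline{A_{j,k-1}}=0,
\]
which is \eqref{circle}.
\end{proof}

\subsection{Proof of Theorem \ref{manifold}}

Let $Z_\lambda(x)=G(x,y_\delta(x))$, and let $\omega[x]$ be $\lambda$ times the vorticity \eqref{ansatz} with $y=y_\delta(x)$. Below, $\omega_j$ still denotes the measure \eqref{ansatz}.

\medskip
\textbf{Step I: Statements (i), (ii) and (v).} The weight $2^{|k|}$ makes the curves analytic. They are embedded and disjoint because $h_j$ and $Q_j$ are $O(\delta)$. Hence (ii) follows from Lemmas \ref{BR} and \ref{fixed} after rescaling time. By \eqref{frozen} and Lemma \ref{first}, $\Re h_j=O(\delta^2)$, so
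\begin{equation}\label{round}
|\hat z_j|=r_j+O(\delta^2).
\end{equation}
Write the Cauchy integral in \eqref{cauchy} as $\delta\Phi_j$. Plemelj's formula and \eqref{algebra} bound its traces, so $|\Phi_j|\le C$ on $\C$ by the maximum principle. The continuity statements in (i) now follow from the continuity of $y_\delta$ and dominated convergence.

The modified equations are invariant under $(x,y(\alpha))\mapsto(e^{i\varphi}x,y(\alpha-\varphi))$ and under permutations of identical cores. Equivariance therefore follows from the uniqueness of the fixed points. The measure $\omega_j$ determines $z_j$ up to a shift of $\alpha$. The shift is fixed by the positivity of the coefficient of $\zeta$ in $z_j$. The coefficients of $\zeta^2$ and $\zeta^0$ then give $w_j$ and $c_j$. This proves (v).

\medskip
\textbf{Step II: Statement (iii).} In the rescaled time, \eqref{xeq} and Lemma \ref{first} give $\dot c_j=w_j+\overline{A_{j,0}}+O(\delta)$. Next,
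\begin{equation}\label{Pj}
\delta^{-1}\int z\,d\omega_j=m_jc_j+\delta^{-1}\int\hat z_jq_j\,d\alpha=m_jc_j+2\pi i\,r_j^2w_j+\delta B_j(x).
\end{equation}
Here $B_j$ is a regular expression evaluated at $(x,y_\delta(x))$, so it is bounded and Lipschitz uniformly in $\delta$. Since $Z_\lambda$ is uniformly bounded, the derivative of $\delta B_j$ along $Z_\lambda$ is $O(\delta)$. By \eqref{impulse}, \eqref{frozen} and Lemma \ref{first}, the derivative of the left side of \eqref{Pj} along $Z_\lambda$ is
\[
\delta^{-2}\,\overline{\int W_j(z_j)q_j\,d\alpha}=\overline{\textstyle\sum_nA_{j,n}M_{j,n}}+O(\delta).
\]
Comparison with \eqref{grad} and \eqref{rigid} proves (iii).

\medskip
\textbf{Step III: Statement (iv).} The sets $D_j$ and $B_{r_j}(c_j)$ have the same area. By \eqref{round} they differ only within an annulus of width $O(\delta^2)$, on which $|z-c_j|^2-r_j^2=O(\delta^2)$. Hence
\begin{equation}\label{inertia}
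\int_{D_j}|z-c_j|^2dA=\frac\pi2r_j^4+O(\delta^4).
\end{equation}
By \eqref{round} and \eqref{inertia}, $\int|z-c_j|^2d\omega_j$ is independent of $x$ up to $O(\delta^2)$. Together with \eqref{Pj}, this gives the expansion of $I$.

For $l\ne j$ we have
\[
\iint\log|z-z'|\,d\omega_j\,d\omega_l=\delta^2m_jm_l\log|c_j-c_l|+\Re\iint\log\big(1+\kappa_{jl}(\hat z_j-\hat z_l)\big)q_jq_l\,d\alpha\,d\alpha' .
\]
By \eqref{frozen}, this equals $\delta^2\iint\log|z-z'|\,d\mu_j\,d\mu_l+O(\delta^3)$.

It remains to compute $E[\omega_j]$. This is the renormalised kinetic energy of $i(z-c_j)\mathbf 1_{D_j}+\delta\overline{\Phi_j}$. The first summand contributes $\frac\pi4r_j^4+O(\delta^4)$. By Green's formula and \eqref{round}, the cross term is
\[
\delta\Re\int_{D_j}i(z-c_j)\Phi_j\,dA=\frac\delta2\Re\oint_{\partial D_j}\big(|z-c_j|^2-r_j^2\big)\Phi_j\,dz=O(\delta^3).
\]
Let $\overline{\Phi_j^0}$ be the velocity field of $\mu_j$. Both $\Phi_j$ and $\Phi_j^0$ are uniformly bounded. Their difference is $O(\delta)$ outside any fixed neighbourhood of the circle. It is $O(\delta|z-c_j|^{-2})$ at infinity, since the circulations agree. So the last summand contributes $\delta^2(E[\mu_j]+o(1))$, uniformly on $\cU$. Adding all the terms and multiplying by $\lambda^2$ gives the expansion of $E$. \qed

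\section{Proof of Theorem \ref{teo1}}\label{proof1}

Let $I_0=\sum m_j|\xi_j^0|^2$ and
\[
\mathcal C=\Big\{\xi:\ \sum_jm_j|\xi_j|^2\le I_0+1,\quad H(\xi)\le H(\xi^0)+1\Big\}.
\]
The circulations are positive, so the first inequality bounds every term of $H$ from below. The second then bounds every term from above. Thus $\mathcal C$ is compact and contains no collision. Let $\mathcal O$ be a bounded open neighbourhood of $\mathcal C$ whose closure contains no collision.

Apply Theorem \ref{manifold} with $r_j=1$ and
\[
\pi V^2=H(\xi^0)+2-\min_{\mathcal C}H .
\]
Fix $\lambda$ so large that the term $o(1)$ in (iv) is at most $\frac14$ in modulus and the cores have diameter at most $3$. This choice does not depend on $\ve$, and constants may now depend on it. For small $\ve$, the closure of
\[
\mathcal O_\ve=\{(c,w):\ \ve c\in\mathcal O,\ |w_j|<V\}
\]
meets $\partial\cU$ only where some $|w_j|=V$, and $\mathcal O_\ve\subset\cU$.

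By (i) and (iii), the centres of vorticity of $\omega[c,0]$ are continuous in $c$ and equal to $c+O(1)$. Brouwer's theorem gives $c^0=\xi^0/\ve+O(1)$ for which they equal $\xi^0/\ve$. Let $(c(t),w(t))$ be the maximal integral curve of $Z_\lambda$ in $\mathcal O_\ve$ through $(c^0,0)$.

On $\mathcal O_\ve$, \eqref{Efar} and the definition of $\cI$ give
\[
\cE=H(\ve c)+\pi\sum_j|w_j|^2+\frac{\log\ve}{2\pi}\sum_{l<j}m_lm_j+O(\ve),\qquad \ve^2\cI=\sum_jm_j|\ve c_j|^2+O(\ve).
\]
Since $E$ and $I$ are exactly conserved, (iv) yields, along the whole curve,
\[
\sum_jm_j|\ve c_j(t)|^2\le I_0+C\ve,\qquad H(\ve c(t))+\pi\sum_j|w_j(t)|^2\le H(\xi^0)+\tfrac12+C\ve .
\]
For small $\ve$ it follows that $\ve c(t)\in\mathcal C$ and $\pi|w_j(t)|^2\le\pi V^2-1$. The curve stays in a compact subset of $\mathcal O_\ve$, so it is defined for all $t\in\R$.

By (ii) and the scaling invariance of \eqref{euler},
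\[
\omega_\ve(z,t)=\ve^{-2}\,\omega\big[c(t/\ve^2),w(t/\ve^2)\big](z/\ve)
\]
is an $N$-core solution on $\R$. Its cores have the stated circulations, areas and diameters. Their total variations are at most $4\pi\lambda+m_j$. By (iii), $\xi_j(t)=\ve c_j(t/\ve^2)+O(\ve)$, which gives the bounds on the supports and on the distances. Finally, \eqref{impulse} reads
\[
m_j\overline{\dot\xi_j}=\frac1{2\pi i}\sum_{l\ne j}\iint\frac{d\omega_{\ve,j}(z)\,d\omega_{\ve,l}(z')}{z-z'} .
\]
Expand the kernel about $(\xi_j,\xi_l)$. The linear terms integrate to zero by the definition of the centres, and the remainder is $O(\ve^2)$. This is \eqref{KRerr}. \qed

\section{Proof of Theorem \ref{teo2}}\label{proof2}

We find a horseshoe in a limit of \eqref{rigid} and then show that all its itineraries survive in the Euler equations. Take five cores as follows, where $0<\beta_2\ll\beta_1\ll1$ and $\sigma>0$:
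\begin{itemize}
\item a central core with $(c,w)=(0,0)$, $r^2=\beta_1$ and $m=2\pi$;
\item an inner pair at $\pm(a,v)$, with $r^2=\beta_1$ and $m=2\pi\sigma\beta_1$;
\item an outer pair at $\pm(b,w)$, with $r^2=\beta_2$ and $m=2\pi\beta_2$.
\end{itemize}
By Theorem \ref{manifold}(v), the flow of $Z_\lambda$ preserves this symmetry. For a function $\Psi$ let
\[
e_\sigma[\Psi](b,w)=\tfrac12|w|^2+w\cdot i\nabla\Psi(b)-\sigma\Psi(b).
\]
By Lemma \ref{discs}, to first order in $r_j^2$ a disc of either pair contributes only through the moments \eqref{M01}. Hence, up to additive constants and with remainders small in every $C^k$,
\begin{equation}\label{Eexp}
\cE=4\pi\beta_1e^{\rm in}(a,v)+4\pi\beta_2\,e_1[\Psi](b,w)+O(\beta_2^2),\qquad e^{\rm in}=e_\sigma[\log|\cdot|]+O(\beta_1).
\end{equation}
Here $\Psi=\frac1{2\pi}\log|\cdot|*\mu$, where $\mu$ is the minimiser for the three inner discs. By \eqref{M01} and \eqref{circle},
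\begin{equation}\label{Psi}
\Psi=\log|z|+\beta_1\Psi^1+O(\beta_1^2),\qquad \Psi^1=\sigma\log|z^2-a^2|-\Re\frac{2iva}{z^2-a^2}.
\end{equation}
Equations \eqref{rigid} for the inner pair are canonical in the variables $(a,v-\frac{i\sigma}2a)$, with Hamiltonian $\cE/4\pi\beta_1$. Those for the outer pair are canonical in $(b,w-\frac i2b)$, with Hamiltonian $\cE/4\pi\beta_2$.

\medskip
\textbf{Step I: One pair around the central vortex.} Consider the Hamiltonian $e_\sigma[\log|\cdot|]$. Write $b=\rho e^{i\theta}$, $w=(w_\rho+iw_\theta)e^{i\theta}$ and $\fp=\rho w_\theta-\sigma\rho^2/2$. Then $(\rho,w_\rho)$ and $(\theta,\fp)$ are canonical pairs, and the Hamiltonian is $\frac12w_\rho^2+U_\sigma(\rho,\fp)$ with $U_\sigma=\frac12w_\theta^2+w_\theta/\rho-\sigma\log\rho$. A computation gives
\begin{equation}\label{U}
\partial_\rho U_\sigma=\frac{(\sigma\rho^2+2\fp)(\sigma\rho^2-2\fp-4)}{4\rho^3},\qquad \dot\theta=\partial_\fp U_\sigma=\frac{\fp+1}{\rho^2}+\frac\sigma2 .
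\end{equation}
We mark the coordinates of the inner pair by the subscript $a$. Note that $\cI=-8\pi(\beta_1\fp_a+\beta_2\fp)$.

For the inner pair, let $\Omega\in(0,\frac14)$ and $\ell\in(0,\frac12)$, and take $\sigma=\Omega+\ell^{-2}$ and $\fp_a^0=\sigma\ell^2/2-2$. By \eqref{U}, $\rho_a=\ell$ is a circular orbit with angular velocity $\Omega$. It is a saddle in the radial variables, because $\partial_\rho^2U_\sigma=\sigma(\Omega\ell^2-1)/\ell^2<0$ there. The function $e^{\rm in}$ is rotation invariant, so for small $\beta_1$ the saddle persists at $\fp_a=\fp_a^0$. Its angular velocity is then $\tilde\Omega=\partial_{\fp_a}e^{\rm in}=\Omega+O(\beta_1)$. On the unperturbed orbit, in the frame where $a=\ell$, we have $v=i(\Omega\ell-1/\ell)$. So \eqref{Psi} gives
\begin{equation}\label{Psi1}
\Psi^1=2\sigma\log|z|-3\Re z^{-2}+O(\ell^2)\qquad\text{for }|z|\ge\tfrac34,
\end{equation}
with the same bound on the derivatives of the remainder.

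For the outer pair, take $\fp=-\frac12$. Then $\partial_\rho U_1=(\rho^2-1)(\rho^2-3)/4\rho^3$, while $U_1(1,-\frac12)=0$ and $U_1\to\infty$ as $\rho\to\infty$. So $(\rho,w_\rho)=(1,0)$ is a saddle with a homoclinic loop in $\rho>1$. Along the loop $\dot\theta=\frac12(1+\rho^{-2})\in(\frac12,1)$.

\medskip
\textbf{Step II: A horseshoe in the limit $\beta_2=0$.} Keep the inner pair on its circular orbit, and put $\vartheta=\theta-\theta_a$. The outer pair then has the autonomous Hamiltonian
\[
J=e_1[\Psi]-\tilde\Omega\fp=\tfrac12w_\rho^2+U_1(\rho,\fp)-\Omega\fp+\beta_1J^1+O(\beta_1^2),
\]
which is $\pi$-periodic in $\vartheta$. By \eqref{Psi1}, up to terms independent of $\vartheta$,
\[
J^1=3\Re\big(e^{-2i\vartheta}\,\mathsf G\big)+O(\ell^2),\qquad \mathsf G=\rho^{-2}-2i(w_\rho+iw_\theta)\rho^{-3}.
\]
On the loop, $\mathsf G=(2\rho^2-1)\rho^{-4}-2i\dot\rho\rho^{-3}$.

Near the loop $\partial_\fp J>0$, so we can solve $J=\Omega/2$ for $\fp$. With $\vartheta$ as time, $-\fp$ is a periodic Hamiltonian for $(\rho,w_\rho)$, whose term of order $\beta_1$ is $J^1/(\dot\theta-\Omega)$. We use the theorems of Melnikov and Smale--Birkhoff \cite[Theorems 4.5.3 and 5.3.5]{GH}: if the Melnikov function of such a system has a simple zero, then for small $\beta_1$ an iterate of the period map has a hyperbolic set $\Lambda$, with orbits close to the loop, on which it is conjugate to the full shift on two symbols.

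Terms independent of $\vartheta$ contribute exact derivatives to the Melnikov integral, and so they contribute zero. Up to sign, and with an error $O(\ell^2)$ in $C^1$, the Melnikov function is therefore $\varphi\mapsto3\Re\big(e^{-2i\varphi}\mathsf M(\Omega)\big)$, where
\[
\mathsf M(\Omega)=\int_\R\frac d{dt}\Big(\frac{\mathsf G}{\dot\theta-\Omega}\Big)e^{-2i(\theta-\Omega t)}dt=\frac1{1-\Omega}\int_\R\dot{\mathsf F}(t)\,e^{-2i(1-\Omega)t}dt,\qquad \mathsf F=\mathsf G\,e^{-2i(\theta-t)} .
\]
The second equality holds because the two integrands differ by the derivative of
\[
\Big(\frac1{\dot\theta-\Omega}-\frac1{1-\Omega}\Big)\mathsf G\,e^{-2i(\theta-\Omega t)},
\]
which vanishes at $t=\pm\infty$.

The function $\dot{\mathsf F}$ does not depend on $\Omega$ and decays exponentially. It is not identically zero, since $|\mathsf F|\to1$ at infinity while $|\mathsf F|=(2\rho^2-1)\rho^{-4}<1$ at the turning point of the loop. Its Fourier transform is thus analytic with isolated zeros. We fix, in this order, $\Omega$ with $\mathsf M(\Omega)\ne0$, then $\ell$ so small that the Melnikov function has a simple zero, and then $\beta_1$ so small that $\Lambda$ exists. We take $\beta_1$ small enough that all distances between the five centres exceed $2S\sqrt{\beta_1}$. Finally we fix $V$ larger than twice all the values of $|v|$ and $|w|$ involved.

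\medskip
\textbf{Step III: Comparison with the Euler equations.} We work modulo rotations and modulo the exchange of the two cores in each pair. Let $\beta_2^{2/3}\mathsf Y\in\R^2$ be the deviation of the radial variables of the inner pair from their saddle. We use the coordinates
\[
\vartheta\in\R/\pi\mathbb Z,\qquad X=(\mathsf Y,\rho,w_\rho),\qquad n=\big(\beta_2^{-2/3}(\fp_a-\fp_a^0),\ J-\Omega/2\big).
\]
By \eqref{Eexp}, as $\beta_2\to0$ the field $Z$ converges locally uniformly, with error $O(\beta_2^{1/3})$, to the following limit system. The variable $n$ is constant, the outer pair follows the Hamiltonian $J$, and $\mathsf Y$ solves the equation linearised at the saddle, with a source proportional to $n_1$.

The function $e^{\rm in}-\tilde\Omega\fp_a$ has a critical point at the circular orbit. So, for suitable constants,
\[
\frac{{\rm const}-\cI}{8\pi\beta_1\beta_2^{2/3}}=n_1+O(\beta_2^{1/3}),\qquad \frac{\cE+\frac12\tilde\Omega\cI-{\rm const}}{4\pi\beta_2}=n_2+O(\beta_2^{1/3}).
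\]
Take $\beta_2$ small and then $\lambda$ large. By Theorem \ref{manifold}(ii)--(iv), on a fixed compact set $Z_\lambda$ is as close as we wish to the limit system, and it has an \emph{exact} first integral $\tilde n$, with values in $\R^2$, as close as we wish to $n$.

Let $\mathcal T_\lambda$ and $\mathcal T$ be the iterates, of the order found in Step II, of the return maps to $\vartheta=0$ for $Z_\lambda$ and for the limit system. Since $\dot\vartheta>0$, the map $\mathcal T_\lambda$ is continuous and uniformly close to $\mathcal T$. The restriction $\mathcal T_0$ of $\mathcal T$ to $n=0$ is smooth and has the hyperbolic set $\tilde\Lambda=\{\mathsf Y=0\}\times\Lambda$.

\medskip
\textbf{Step IV: Every itinerary is realised.} Let $(X_k)_{k\ge0}$ be an orbit in $\tilde\Lambda$. By hyperbolicity, the equation
\[
\Delta_{k+1}=D\mathcal T_0(X_k)\Delta_k+\mathsf e_k
\]
has a solution operator $\Delta=\mathcal S\mathsf e$ with exponentially decaying kernel. It satisfies $\sup|\Delta_k|\le C_2\sup|\mathsf e_k|$, with $C_2$ independent of the orbit.

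Choose $\eta_1$ smaller than a third of the distance between the two pieces of $\tilde\Lambda$ that correspond to the two symbols. Take it so small that the nonlinear part of $\mathcal T_0$ is at most $\eta_1/3C_2$ on balls of radius $\eta_1$. Choose $\eta_2$ so that varying $n$ in $|n|\le\eta_2$ changes the $X$-component of $\mathcal T$ by at most $\eta_1/3C_2$. Then fix $\beta_2$ and $\lambda$ so that $|\mathcal T_\lambda-\mathcal T|\le\eta_1/3C_2$ and $|\tilde n-n|\le\eta_2/2$.

Given a sequence with $|\Delta_k|\le\eta_1$, put $n_0=0$ and define recursively
\[
(X_{k+1}',n'_{k+1})=\mathcal T_\lambda(X_k+\Delta_k,n_k),\qquad \mathsf e_k=X'_{k+1}-X_{k+1}-D\mathcal T_0(X_k)\Delta_k,
\]
where $n_{k+1}$ is the radial retraction of $n_{k+1}'$ onto $|n|\le\eta_2$. Then $|\mathsf e_k|\le\eta_1/C_2$. So $\Delta\mapsto\mathcal S\mathsf e$ maps the compact convex set $\{\sup|\Delta_k|\le\eta_1\}$, with the product topology, continuously into itself. By the Schauder--Tychonoff theorem it has a fixed point, and there $X'_{k+1}=X_{k+1}+\Delta_{k+1}$.

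At the fixed point the retraction never acts. Indeed, if it has not acted up to step $k$, then the points so far lie on a true orbit. Conservation of $\tilde n$ then gives $|n'_{k+1}|\le\eta_2$. We have obtained a forward orbit of $\mathcal T_\lambda$ that stays within $\eta_1$ of $(X_k)$. Shifting the initial index to $-\infty$ and using compactness gives two-sided orbits.

Let $\Sigma$ be the set of points whose whole $\mathcal T_\lambda$-orbit satisfies $\operatorname{dist}(X,\tilde\Lambda)\le\eta_1$ and $|n|\le\eta_2$. It is compact and invariant. The itinerary maps it continuously into the full shift, and we have just shown that this map is onto.

Let $\mathcal K$ be the set of velocity fields of $\omega[x]$, where $x$ ranges over the $Z_\lambda$-orbits through $\Sigma$ and their rotations. By Theorem \ref{manifold}(i), (ii) and (v), $\mathcal K$ is compact, and the flow and the coordinates $(\vartheta,X,n)$ descend to it. This flow is a suspension, with continuous return time, of a map with positive topological entropy. It therefore has positive topological entropy. \qed

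\appendix
\section{Linearisation Around the Shielded Vortex}\label{app}

The instability of circular vortex sheets is classical; see for instance \cite{MT}. We record the form that we need.

\begin{lemma}\label{green}
For $k\ge1$, the operator \eqref{L} satisfies
\begin{equation}\label{Lk}
(Lf)_k=-\frac i2(k-1)\big(f_k+\overline{f_{-k}}\big),\qquad (Lf)_{-k}=\frac i2\big((k-1)f_{-k}-(k+1)\overline{f_k}\big).
\end{equation}
Suppose that $\phi$ contains only frequencies $|k|\ge2$ and $\|\phi\|_{0,0}<\infty$. Then $\dot y=Ly+\phi$ has exactly one solution $y=\mathcal G\phi$ with these frequencies and with coefficients bounded on $\R$. The operator $\mathcal G$ commutes with time translations, and there is an absolute constant $C_0$ such that
\[
\|\mathcal G\phi\|_{1,\eta}\le C_0\|\phi\|_{0,\eta},\qquad \eta\in\{0,\tfrac14\}.
\]
\end{lemma}

\begin{proof}
The $n$-th coefficient of $\bar f+f-i\partial_\alpha f$ is $\overline{f_{-n}}+(n+1)f_n$. By \eqref{P}, the conjugated term in \eqref{L} has the coefficient $f_k+(1-k)\overline{f_{-k}}$ at the frequency $k$. At the frequency $-k$ it has the coefficient $-f_{-k}-(k+1)\overline{f_k}$. Adding $i\partial_\alpha f$ gives \eqref{Lk}.

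For $k\ge2$, the operator $L$ therefore acts on $(y_k,\overline{y_{-k}})$ as the matrix
\[
-\frac i2\begin{pmatrix}k-1&k-1\\-(k+1)&k-1\end{pmatrix}.
\]
Its eigenvalues and eigenvectors are
\[
-\frac i2(k-1)\pm\frac12\sqrt{k^2-1},\qquad \Big(1,\ \pm i\sqrt{\tfrac{k+1}{k-1}}\Big).
\]
The change of basis and its inverse are bounded uniformly in $k\ge2$. Each of the two scalar equations has a unique bounded solution, obtained by integrating from $t=+\infty$ or from $t=-\infty$. In the norm $|\cdot|_\eta$, this solution is at most
\[
\Big(\tfrac12\sqrt{k^2-1}-\eta\Big)^{-1}\le\frac5{1+k}
\]
times the source. Summing over $k$ proves the estimate.
\end{proof}

\end{document}
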